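\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Pro}[equation]{Proposition}

\newcommand{\RR}{\mathbf{R}}
\renewcommand{\SS}{\mathbf{S}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{d}}

\title{Uniqueness of blowups for cylinders over closed shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove uniqueness of blowups for mean curvature flow, in any dimension and codimension, at singularities modeled on $\Gamma\times\RR^m$, where $\Gamma$ is a closed shrinker, provided that the formal deformations of this cylinder split off $\RR^m$. No integrability or stability is required of $\Gamma$. We verify the hypothesis for Angenent's torus and for products of two spheres, so uniqueness is unconditional there. For a completely arbitrary $\Gamma$, we get uniqueness at each point where the singular set has no gaps.
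\end{abstract}

\maketitle

\section{Introduction}

We prove uniqueness of tangent flows for mean curvature flow (MCF) at cylindrical singularities whose cross-section need not be round. By a \emph{cylinder} we will mean any product
\begin{align}
\cC=\Gamma^k\times\RR^m\subset\RR^{N-m}\times\RR^m\,,\qquad k,m\geq1\,,\quad n=k+m\,,
\end{align}
where $\Gamma$ is a smooth closed embedded shrinker. In codimension one, each of these is a tangent flow of some closed embedded flow, \cite{CLSZ}.

Simon's method, \cite{S1}, gives uniqueness for closed shrinkers, \cite{Sc}, and has been extended to asymptotically conical ones, \cite{ChS}, \cite{LZ}. Cylinders have required other ideas. Colding--Minicozzi proved uniqueness when $\Gamma$ is a round sphere, first for hypersurfaces, \cite{CM2}, and then in all codimension, \cite{CM3}. The closest result to ours is due to Zhu, \cite{Z}. He allows other cross-sections, but requires, among other things, that rotations, translations and the dilation give all solutions of $L_\Gamma\varphi=\frac d2\varphi$, $d=0,1,2,\dots$, where $L_\Gamma$ is the Jacobi operator. His examples are the round spheres and, for type I flows, the immersed Abresch--Langer curves. As far as we know, the sphere is the only embedded cross-section for which uniqueness had been established.

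We replace these restrictions by a purely formal condition. The cylinder is \emph{formally split} if every power series solution of the shrinker equation that starts at $\cC$ is, once its axis is rotated into place, independent of the $\RR^m$ variable; see Definition \ref{d:split}. The cross-section is free to deform, and the obstructions may occur at any order.

\begin{Thm}\label{t:main}
Let $M^n_t$ be a MCF in $\RR^N$, and suppose that one tangent flow at a point is a formally split cylinder $\cC$ with multiplicity one. Then $\cC$ is the only tangent flow at that point. That is, neither the cross-section nor the axis depends on the sequence of rescalings.
\end{Thm}

\begin{Thm}\label{t:examples}
For all $m$ and $N$, the cylinder $\Gamma\times\RR^m$ is formally split if $\Gamma$ is
\begin{enumerate}
\item a round sphere;
\item any surface on which the only solutions of $L_\Gamma\varphi=\frac12\varphi$ are translations;
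\item Angenent's torus in $\RR^3$;
\item a product $\SS^{k_1}_{\sqrt{2k_1}}\times\SS^{k_2}_{\sqrt{2k_2}}$.
\end{enumerate}
\end{Thm}

Case (1) recovers the main theorem of \cite{CM3}. In (2), nothing is assumed about the Jacobi fields of $\Gamma$ or about its other eigenvalues. Zhu's hypotheses fail in both (3) and (4). Angenent's torus has extra solutions of $L_\Gamma\varphi=\varphi$, \cite{BK}, and a product of spheres has extra solutions for each of $d=0,1,2$.

We know of no cylinder that fails to be formally split, but we have not proven that there is none. Uniqueness at every point for every $\Gamma$ is therefore left open. However, the hypothesis can be dropped when the singular set fills out the axis. Let $\Theta$ be the Gaussian density. We say that there are \emph{no gaps} at $(x_0,t_0)$ if there is $\kappa>0$ so that, for all small $r$, there are $m$ points $(x_i,t_i)$ with $\Theta(x_i,t_i)\geq\Theta(x_0,t_0)$ and
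\begin{align}
|x_i-x_0|\leq r\,,\quad |t_i-t_0|\leq r^2\,,\quad |(x_1-x_0)\wedge\dots\wedge(x_m-x_0)|\geq\kappa\,r^m\,.
\end{align}
This is modeled on Simon's condition for minimal submanifolds, \cite{S2}.

\begin{Thm}\label{t:nogaps}
Let $\Gamma$ be any closed embedded shrinker. If $\Gamma\times\RR^m$ is a multiplicity one tangent flow at a point with no gaps, then it is the only tangent flow there.
\end{Thm}

\subsection{Key difficulties for a general cross-section}

Each solution of $L_\Gamma\varphi=\frac d2\varphi$ gives Jacobi fields on $\cC$ that grow to order $d$ along the axis. Their graphs leave every tubular neighborhood, so the reduction to the kernel produces only a formal series. In addition, $\Gamma$ may be non-integrable or non-isolated, so one cannot expect to bound the distance to $\cC$.

The same issues arise in Ricci flow. There, Li recently proved uniqueness for the product of any closed positive Einstein manifold with $\RR^m$, \cite{L}. He combines a \L ojasiewicz inequality on the compact factor with a second order ``radial obstruction'', due to Fang--Li, that controls every Jacobi field depending on the axis. Lemma \ref{l:radial} is a MCF counterpart of this obstruction. Here, however, it has no sign in general. When $\Gamma$ lies in a sphere, it vanishes on all Jacobi fields that are linear along the axis. This is why we allow obstructions of arbitrary order.

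To do so, we use the real Nullstellensatz and Artin approximation to turn the absence of formal arcs into an inequality of finite order. This device appears in the recent proof of uniqueness at the first singular time for embedded surfaces in $\RR^3$, \cite{O}, where it is applied to round cylindrical ends.

\subsection{Applications}

The proofs of Theorems \ref{t:main} and \ref{t:nogaps} give a polynomial rate of convergence for the rescaled flow; see \eqref{e:rate}. They also give:

\begin{Cor}\label{c:apps}
\begin{enumerate}
\item If $\cC$ is formally split, then every smooth embedded shrinker with entropy at most $\lambda_0$ that is sufficiently close to $\cC$ as a measure splits off $\RR^m$ and has the same Gaussian area as $\cC$.
\item Fix a MCF and a time $t_0$. Let $\mathcal B$ be the set of $x$ where some tangent flow at $(x,t_0)$ is a multiplicity one cylinder with $m$-dimensional axis, but the tangent flow is not unique. Then $\mathcal B$ meets each $m$-dimensional $C^1$ submanifold in a set of $\mathcal H^m$-measure zero.
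\end{enumerate}
\end{Cor}

\subsection{Overview of the proof}

Let $F$ be the Gaussian area and $-\phi$ its gradient. Instead of the distance to $\cC$, we use the \emph{tilt} $\omega$, which measures the failure to be translation invariant along an $m$-plane. The main estimate, Theorem \ref{t:discrete}, holds for every $\Gamma$. It says roughly that for each $M$ there is $\beta>0$ with
\begin{align}\label{e:rough}
|F-F(\cC)|\lesssim\left(\|\phi\|+\omega^M\right)^{1+\beta}\,.
\end{align}
Formal splitting gives $\omega^M\lesssim\|\phi\|$ for large $M$. The absence of gaps gives $\omega^2\lesssim F-F(\cC)+\|\phi\|$. In either case $\omega$ drops out of \eqref{e:rough}, leaving a \L ojasiewicz inequality.

For entire graphs, \eqref{e:rough} is proven in Section \ref{s:graphs}. To apply it to a flow, set $\eta=\|\phi\|+\omega$. Almost translation invariance makes the flow close to $\cC$ out to distance about $\sqrt{\log1/\eta}$ along the axis. After a fixed time, the rescaling has multiplied this distance by as large a factor as we wish. The Gaussian area that remains outside is then below any prescribed power of $\eta$. This outward propagation goes back to \cite{CIM}, and radii of this size are used in \cite{BL}. Working with the tilt lets us reach them in a single step.

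\section{Gaussian area and tilt}

Let $\Sigma^n\subset\RR^N$ be a submanifold or an integral varifold. Set
\begin{align}
F_{z,\tau}(\Sigma)=(4\pi\tau)^{-\frac n2}\int_\Sigma\e^{-\frac{|x-z|^2}{4\tau}}\,,\qquad F=F_{0,1}\,,\qquad\rho=(4\pi)^{-\frac n2}\e^{-\frac{|x|^2}4}\,.
\end{align}
We always assume that the entropy $\sup_{z,\tau}F_{z,\tau}$ is at most $\lambda_0$. Constants may depend on $\lambda_0$, $N$ and $\cC$. Norms $\|\cdot\|$ without a subscript are $L^2$ norms with weight $\rho$.

As in \cite{CM3}, $\bH=-\Tr A$ and $\phi=\frac12x^\perp-\bH$, so shrinkers have $\phi=0$. For integral varifolds, $\bH$ is still normal, \cite{B}. If $\|\phi\|<\infty$ and the vector field $Y$ and its derivative grow polynomially, then
\begin{align}\label{e:fv}
\int_\Sigma\left(\dv_\Sigma Y-\tfrac12\langle x,Y\rangle\right)\rho=-\int_\Sigma\langle\phi,Y\rangle\,\rho\,.
\end{align}

Define a quadratic form $T=T(\Sigma)$ on $\RR^N$, and the tilt $\omega$, by
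\begin{align}
T(v,w)=\int_\Sigma\langle v^\perp,w^\perp\rangle\,\rho\,,\qquad\omega(\Sigma)=\min_{\dim P=m}\Tr_PT\,.
\end{align}
Thus $\omega$ is the sum of the $m$ smallest eigenvalues of $T$. Since $\Gamma$ is closed, the kernel of $T(\cC)$ is exactly $\RR^m$.

\subsection{Two estimates for the tilt}

The first of these will give the second order obstruction.

\begin{Lem}\label{l:radial}
Let $v$ be a unit vector and $Y=(|x|^2-2n)\langle x,v\rangle\,v+(2-\langle x,v\rangle^2)\,x$. Then
\begin{align}\label{e:radial}
\int_\Sigma(|x|^2-2n)\,|v^\perp|^2\,\rho=\int_\Sigma\langle\phi,Y\rangle\,\rho\,.
\end{align}
\end{Lem}

\begin{proof}
We have $\dv_\Sigma Y=(|x|^2-2n)|v^T|^2+2n-n\langle x,v\rangle^2$ and $\frac12\langle x,Y\rangle=|x|^2-n\langle x,v\rangle^2$. The difference is $-(|x|^2-2n)|v^\perp|^2$. Now use \eqref{e:fv}.
\end{proof}

The second is a quantitative form of the computation in section 7 of \cite{CM1}.

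\begin{Lem}\label{l:center}
If $|z|\leq1$, $|a|\leq\frac14$, $E\geq0$ and $F_{z,1+a}(\Sigma)\geq F(\Sigma)-E$, then
\begin{align}
T(z,z)\leq C\,(E+\|\phi\|)^{\frac12}\,.
\end{align}
\end{Lem}

\begin{proof}
For $s\in[0,1]$, set $\tau=1+as^2$ and $Z_s=z+asx$, and let $\rho_s$ be the weight in $F_{sz,\tau}$. Differentiating gives
\[
\partial_s\rho_s=-\tfrac1\tau\dv_\Sigma(\rho_sZ_s)+\tfrac{\rho_s}{2\tau^2}\langle(x-sz)^\perp,Z_s\rangle\,.
\]
Since $\bH-\frac1{2\tau}(x-sz)^\perp=\frac s{2\tau}Z_s^\perp-\phi$, it follows that
\[
\frac d{ds}F_{sz,\tau}(\Sigma)=-\frac s{2\tau^2}\int_\Sigma|Z_s^\perp|^2\rho_s+\frac1\tau\int_\Sigma\langle\phi,Z_s\rangle\rho_s\,.
\]
As $\tau\in[\frac34,\frac54]$, both $\rho_s^2/\rho$ and $\rho^2/\rho_s$ have Gaussian decay. In particular, the last term is at most $C\|\phi\|$. Integrating in $s$, we find $s_1\in[\frac14,\frac12]$ and $s_2\in[\frac34,1]$ with $\int|Z^\perp_{s_i}|^2\rho_{s_i}\leq C(E+\|\phi\|)$. By Cauchy--Schwarz, $\int|Z_{s_i}^\perp|\,\rho\leq C(E+\|\phi\|)^{1/2}$. The lemma follows from $(s_2-s_1)z=s_2Z_{s_1}-s_1Z_{s_2}$ and $|z^\perp|^2\leq|z^\perp|$.
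\end{proof}

\subsection{Rescaled flows}

A MCF will mean a unit-regular integral Brakke flow with entropy at most $\lambda_0$. This includes smooth flows of closed embedded submanifolds up to the first singular time. Tangent flows are considered for negative times. We use three standard facts:
\begin{enumerate}
\item[(F1)] A sequence of MCFs has a subsequence converging to a MCF, \cite{I}, \cite{SW}.
\item[(F2)] Wherever the limit is smooth with multiplicity one, the convergence is smooth, \cite{W}, \cite{SW}.
\item[(F3)] A MCF that equals $\sqrt{-t}\,\cC$ on a time interval does so at all later negative times.
\end{enumerate}
For (F3), note that the density ratios at a fixed small scale are uniformly close to one at times near the end of the interval. By \cite{W}, the flow stays smooth with bounded curvature a little longer, and such flows are unique, \cite{CY}.

The rescaled flow is $\Sigma_t=\e^{t/2}M_{-\e^{-t}}$. For $t<t'$ and $\psi\geq0$, with $\psi$ and $\nabla\psi$ of polynomial growth, Brakke's inequality reads
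\begin{align}\label{e:brakke}
\int_{\Sigma_{t'}}\psi\rho-\int_{\Sigma_t}\psi\rho\leq\int_t^{t'}\!\!\int\left(\langle\nabla\psi,\phi\rangle-\psi|\phi|^2\right)\rho\,.
\end{align}
Fix $\psi_j\in C_c^\infty(\RR^N)$ that are dense among such functions with $0\leq\psi\leq1$ and $|\nabla\psi|\leq1$. Then
\[
\dist(\Sigma,\Sigma')=\sum_j2^{-j}\left|\int_\Sigma\psi_j\rho-\int_{\Sigma'}\psi_j\rho\right|
\]
metrizes convergence as measures. By the entropy bound, $F$ and the matrix $I(\Sigma)=\int_\Sigma x\otimes x\,\rho$ are continuous for $\dist$. Taking $Y=\langle x,v\rangle v$ in \eqref{e:fv}, and then taking the trace, gives
\begin{align}\label{e:TI}
|T-F\,\mathrm{Id}+\tfrac12I|+|\Tr I-2nF|\leq C\|\phi\|\,.
\end{align}

\begin{Lem}\label{l:move}
Let $\Sigma_t$, $t\in[0,S]$, be a rescaled MCF and $\delta^2=F(\Sigma_0)-F(\Sigma_S)$. Then $\int_0^S\|\phi\|^2\leq\delta^2$ and, for $t,t'\in[0,S]$,
\begin{align}
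\dist(\Sigma_t,\Sigma_{t'})&\leq C_S\,\delta\,,\\
|T(\Sigma_t)-T(\Sigma_{t'})|&\leq C_S\left(\delta+\|\phi(t)\|+\|\phi(t')\|\right)\,.
\end{align}
\end{Lem}

\begin{proof}
The first claim is \eqref{e:brakke} with $\psi=1$. The second follows by using both $\psi_j$ and $1-\psi_j$. For $t<t'$, using $\psi=\langle x,v\rangle^2$ shows that $I(\Sigma_t)-I(\Sigma_{t'})+C_S\,\delta\,\mathrm{Id}$ is nonnegative. Its norm is thus at most its trace, and \eqref{e:TI} gives the last claim.
\end{proof}

\section{Formal deformations of a cylinder}\label{s:formal}

In this section, we define formal splitting and prove Theorem \ref{t:examples}.

Write $x=(\xi,y)\in\RR^{N-m}\times\RR^m$. A small normal field $u$ on $\cC$ takes values in $\RR^{N-m}$, so its graph has Gaussian area
\begin{align}
F(u)=\int_\cC\cA(\xi,u,\nabla u)\,\rho\,,
\end{align}
where $\cA$ does not depend on $y$. It is smooth in $\xi$, analytic in $(u,\nabla u)$ and even in $\nabla_yu$. The negative gradient of $F$ therefore has the form
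\begin{align}\label{e:M}
\cM(u)=\cM_0(\xi,u,\nabla u,\nabla^2u)+\sum_iy_i\,\cM_i(\xi,u,\nabla u)\,,
\end{align}
where the functions on the right are analytic in $u$ and its derivatives, and each $\cM_i$, $i\geq1$, is odd in $\nabla_yu$. Geometrically, $\cM(u)$ is $\cA$ times the projection to the normal bundle of $\cC$ of the field $\phi$ of the graph.

We have $\cM(0)=0$. The linearization is, \cite{CM3},
\[
L=\cL+\tfrac12+\sum_{i,j}\langle\cdot,A_{ij}\rangle A_{ij}\,,\qquad\cL=\Delta-\tfrac12\nabla_{x^T}\,.
\]
On any shrinker, $L\bH=\bH$ and $Lv^\perp=\frac12v^\perp$ for constant $v$. On $\cC$ we have $L=L_\Gamma+\cL_y$. Let $h_\alpha(y)$ be the orthonormal Hermite polynomials, so $\cL_yh_\alpha=-\frac{|\alpha|}2h_\alpha$. The kernel $K$ of $L$ is finite dimensional and is spanned by the fields $\varphi\,h_\alpha$ with $L_\Gamma\varphi=\frac{|\alpha|}2\varphi$. Write $K=K_0\oplus K_+$, according to whether $\alpha=0$ or not.

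Let $T(u)$ be the form $T$ of the graph, and let $B(u)$ be its off-diagonal block, on $\RR^m\times\RR^{N-m}$. Since $\partial_{y_i}+\partial_{y_i}u$ is tangent to the graph,
\begin{align}\label{e:eperp}
\partial_{y_i}^\perp=-(\partial_{y_i}u)^\perp\,.
\end{align}

If $u=\sum_{j\geq1}s^ju_j$ is a formal series of smooth normal fields, each polynomial in $y$, then Taylor expansion defines $\cM(u)$, $F(u)$ and $T(u)$ as formal series in $s$. Integral identities such as \eqref{e:radial} remain valid for these series. To see this, truncate $u$, multiply by a cutoff in $y$, expand the identity in $s$, and let the cutoff tend to one.

\begin{Def}\label{d:split}
Such a series is a \emph{formal deformation} of $\cC$ if $\cM(u)=0$. It is \emph{balanced} if $B(u)=0$. The cylinder $\cC$ is \emph{formally split} if every balanced formal deformation is independent of $y$.
\end{Def}

Balancing says that $\RR^m$ is an invariant subspace of $T$. Its only role is to fix the axis.

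\subsection{A second order criterion}

For $d\geq2$, set $E_d=\ker(L_\Gamma-\frac d2)$. Let $E_1$ be the orthogonal complement of the translations in $\ker(L_\Gamma-\frac12)$.

\begin{Pro}\label{p:second}
The cylinder $\cC$ is formally split if, for each $d\geq1$, the following form is positive definite on $E_d$:
\begin{align}
Q_d(\varphi)=\int_\Gamma|\varphi|^2\left(|\xi|^2-2k+4d-4\right)(4\pi)^{-\frac k2}\e^{-\frac{|\xi|^2}4}\,.
\end{align}
\end{Pro}

We first identify the leading term that depends on $y$.

\begin{Lem}\label{l:lead}
Let $u$ be a balanced formal deformation with $u_j$ independent of $y$ for $j<\ell$. Let $w$ be $u_\ell$ minus its Gaussian average in $y$. Then $w=\sum_{\alpha\ne0}\varphi_\alpha h_\alpha$ with $\varphi_\alpha\in E_{|\alpha|}$.
\end{Lem}

\begin{proof}
The coefficient of $s^\ell$ in $\cM(u)=0$ shows that $Lu_\ell$ is independent of $y$. Hence $Lw=0$. By \eqref{e:eperp}, the coefficient of $s^\ell$ in $B(u)=0$ gives $\int\langle\partial_{y_i}w,v^\perp\rangle\rho=0$ for all $v\in\RR^{N-m}$. This says that $\varphi_\alpha\in E_1$ when $|\alpha|=1$.
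\end{proof}

\begin{proof}[Proof of Proposition \ref{p:second}]
Let $u$, $\ell$ and $w$ be as in Lemma \ref{l:lead}. By induction on $\ell$, it is enough to show that $w=0$. Sum \eqref{e:radial} over $v=\partial_{y_i}$ and take the coefficient of $s^{2\ell}$ to get
\[
0=\int_\cC|\nabla_yw|^2\left\{(|\xi|^2-2k)+(|y|^2-2m)\right\}\rho\,.
\]
We have $\partial_{y_i}h_\alpha=\sqrt{\alpha_i/2}\;h_{\alpha-e_i}$. If $|\gamma|=|\gamma'|$, then the Gaussian integral of $h_\gamma h_{\gamma'}(|y|^2-2m)$ is $4|\gamma|\,\delta_{\gamma\gamma'}$. Terms of different degrees do not interact, since the $E_d$ are mutually orthogonal. The right side is therefore $\sum_\alpha\frac{|\alpha|}2Q_{|\alpha|}(\varphi_\alpha)$, and $w=0$.
\end{proof}

\begin{proof}[Proof of (1) and (2) in Theorem \ref{t:examples}]
In both cases $E_1=0$. For $d\geq2$, the factor $|\xi|^2-2k+4d-4$ is at least $4$ on the round sphere, and at least $|\xi|^2$ when $k=2$.
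\end{proof}

\subsection{Angenent's torus}

Let $(r,\vartheta,z)$ be cylindrical coordinates on $\RR^3$ and $\nu$ the outward normal. We use two known facts. First, the profile curve is strictly convex and symmetric under $z\to-z$; see \cite{A} and Lemma 2 and Propositions 4 and 7 in \cite{D}. Second, $L_\Gamma$ acts on $\varphi\cos(j\vartheta)\,\nu$ and $\varphi\sin(j\vartheta)\,\nu$ by an ordinary differential operator $L_j=L_0-j^2/r^2$, and the positive function $r^{-1}\e^{|x|^2/4}$ satisfies $L_1\varphi=\varphi$; see Theorem 6.1 in \cite{BK}.

\begin{proof}[Proof of (3) in Theorem \ref{t:examples}]
Since $k=2$, we only need $Q_1>0$ on $E_1$. In directions orthogonal to $\RR^3$ we have $L_\Gamma=\cL+\frac12$, and the solutions are constant, so they are translations. It remains to consider $L_j\varphi=\frac12\varphi$. We can assume that $\varphi$ is odd or even in $z$. It then solves a Dirichlet or Neumann problem on the upper half of the profile. The translations give $L_0\nu_z=\frac12\nu_z$ and $L_1\nu_r=\frac12\nu_r$.

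By convexity, $\nu_z$ is positive inside the upper half, so it is the Dirichlet ground state of $L_0$. Hence the only odd solutions, for any $j$, are the multiples of $\nu_z$. Neumann eigenvalues are simple, so the even solutions with $j=1$ are the multiples of $\nu_r$.

A nonzero even solution with $j=0$ would have exactly one zero in the upper half, by Sturm separation against $\nu_z$. It would thus be the second Neumann eigenfunction. Since $H=\frac12\langle x,\nu\rangle$ is even and $L_0H=H$, the function $H$ would be the first. This is impossible, as $H$ has opposite signs at the two ends.

Thus $E_1$ contains only frequencies $j\geq2$. Since $L_1$ has a positive eigenfunction with eigenvalue $1$, we have $L_1\leq1$ and $L_j\leq1-3/r^2$. Consequently, $L_j\varphi=\frac12\varphi$ implies $\|\varphi/r\|^2\leq\frac16\|\varphi\|^2$. By Cauchy--Schwarz, $\|r\varphi\|^2\geq6\|\varphi\|^2$. Different Fourier modes are $Q_1$-orthogonal and $|\xi|\geq r$, so $Q_1\geq2\|\cdot\|^2$ on $E_1$.
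\end{proof}

\subsection{Products of two spheres}

Here $E_1\ne0$ and $Q_1\equiv0$, so we must go to higher order. The compact product is known to be obstructed at third order, \cite{ELS}, \cite{SZ}. We compute the sign of that obstruction below, since we need it.

Let $\xi_1,\xi_2$ be the positions on the two spheres, with $k_1\geq k_2$. Let $\nabla_i$ and $\Delta_i$ act on the $i$-th sphere. The lowest eigenvalues of $-\Delta_i$ are $0$, $\frac12$ and $1+\frac1{k_i}$. Write a normal field as $u=w_1\xi_1+w_2\xi_2+u'$, with $u'$ orthogonal to the span of $\Gamma$. Then $L$ is $\cL+1$ on $w_i$ and $\cL+\frac12$ on $u'$.

Expand $F(u)=F(0)+\sum_{j\geq2}F_j(u)$ into homogeneous terms. The functional $F$ is even in $u'$. When $u'=0$,
\begin{align}\label{e:logA}
\log\cA=\sum_ik_i\left(\log(1+w_i)-w_i-\tfrac12w_i^2\right)+\tfrac12\log\det\left(\delta_{ij}+2\sqrt{k_ik_j}\,\tilde g(dw_i,dw_j)\right),
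\end{align}
where $\tilde g$ is the product metric with the $i$-th sphere scaled by $1+w_i$. In particular,
\begin{align}\label{e:F23}
F_2=\sum_ik_i\int\left(|\nabla w_i|^2-w_i^2\right)\rho\,,\qquad F_3=\sum_ik_i\int\Big(\tfrac13w_i^3-2\sum_jw_j|\nabla_jw_i|^2\Big)\rho\,.
\end{align}

\begin{proof}[Proof of (4) in Theorem \ref{t:examples}]
Suppose that a balanced formal deformation $u$ depends on $y$.

\emph{Step 1: Normalization.} Formal rotations of $\RR^{N-m}$ act on balanced formal deformations: rotate, and write each slice as a normal graph again. They preserve $\Tr_{\RR^m}T$ and thus, by \eqref{e:eperp}, the first order at which $y$ appears. We can therefore assume that the order $\ell$ of the first nonzero coefficient $J=u_\ell\in K$ is as large as possible. A further rotation $\exp(s^\ell\Omega)$ adds any rotation field to $J$, and $J$ stays nonzero by maximality.

The rotation fields consist of the $u'$ that are linear in $(\xi_1,\xi_2)$, and the pairs $(w_1,w_2)=(c/k_1,-c/k_2)$ with $c$ bilinear in $(\xi_1,\xi_2)$. Using these and Lemma \ref{l:lead}, we arrange that $J$ has $u'=0$ and
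\[
w_1=c+e_1+b_1\,,\qquad w_2=e_2+b_2\,.
\]
Here $c$ is bilinear in $(\xi_1,\xi_2)$, $e_1=\langle y,G_1\xi_2\rangle$ and $e_2=\langle y,G_2\xi_1\rangle$ for matrices $G_i$, and each $b_i(y)$ is a combination of Hermite polynomials of degree two.

The equation $\cM(u)=0$ gives $Lu_j=0$ for $j<2\ell$ and $Lu_{2\ell}=\nabla F_3(J)$. It also gives $\frac d{ds}F(u)=0$ and $\int\langle\cM(u),u\rangle\rho=0$, so $\sum F_j(u)=0=\sum jF_j(u)$. Taking the coefficient of $s^{4\ell}$ in $\sum(j-3)F_j(u)=0$, we conclude that
\begin{align}\label{e:two}
\nabla F_3(J)\perp K\qquad\text{and}\qquad F_4(J)-F_2(u_{2\ell})=0\,.
\end{align}

\emph{Step 2: The cubic term.} By \eqref{e:F23}, parity in $\xi_1$, $\xi_2$ and $y$, and integration by parts on the spheres,
\[
F_3(J)=\int\left\{\tfrac{k_1}3b_1^3+\tfrac{k_2}3b_2^3+(b_1-b_2)(k_1e_1^2-k_2e_2^2)-2k_1\,c\,e_1e_2\right\}\rho\,.
\]
By \eqref{e:two}, $J$ is a critical point of this cubic. Varying both $b_i$ by $|y|^2-2m$ gives $8\int(k_1b_1^2+k_2b_2^2)\rho=0$, so $b_1=b_2=0$. Varying $b_1$ alone then shows that $G_1G_1^T$ is a positive multiple of $G_2G_2^T$. Varying $c$ gives $G_1^TG_2=0$. The ranges of $G_1$ and $G_2$ are thus both equal and orthogonal, so both vanish. Hence $J$ is given by $(w_1,w_2)=(c,0)$ with $c\ne0$.

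\emph{Step 3: The quartic term.} Set $p=1/k_1\leq q=1/k_2\leq1$ and $\sigma=p+q$. Decompose $c^2=\sum_{i,j\in\{0,1\}}\varphi_{ij}$, where $-\Delta_1\varphi_{ij}=i(1+p)\varphi_{ij}$ and $-\Delta_2\varphi_{ij}=j(1+q)\varphi_{ij}$. Put $n_{ij}=\|\varphi_{ij}\|^2$ and $\lambda_{ij}=i(1+p)+j(1+q)$.

We have $2|\nabla_ic|^2=(\Delta_i+1)c^2$ and $\int c^2|\nabla_ic|^2\rho=\frac16\int c^4\rho$. Together these give
\begin{align*}
R_1&:=2(n_{00}+n_{01})-(1+3p)(n_{10}+n_{11})=0\,,\\
R_2&:=2(n_{00}+n_{10})-(1+3q)(n_{01}+n_{11})=0\,.
\end{align*}
By \eqref{e:logA},
\begin{align*}
F_4(J)&=\int\left\{-\tfrac{k_1}4c^4+3k_1c^2|\nabla_1c|^2-k_1^2|\nabla c|^4+\tfrac{k_1^2}2(|\nabla c|^2-c^2)^2\right\}\rho\\
&=k_1^2\sum\left(\tfrac p4-\tfrac14(2-\lambda_{ij})^2+\tfrac18\lambda_{ij}^2\right)n_{ij}\,.
\end{align*}
The gradients of $F_3$ at $J$ with respect to $w_1$ and $w_2$ are $N_1=k_1\Delta_1c^2$ and $N_2=-k_1(\Delta_2+1)c^2$. By \eqref{e:F23}, a component of $N_i$ on which $-\cL=\lambda$ contributes its squared norm divided by $4k_i(\lambda-1)$ to $F_2(u_{2\ell})$. Thus
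\[
k_1^{-2}F_2(u_{2\ell})=\frac{p(1+p)^2}4\left(\frac{n_{10}}p+\frac{n_{11}}{1+\sigma}\right)+\frac q4\left(-n_{00}+\frac{n_{10}}p+q\,n_{01}+\frac{q^2n_{11}}{1+\sigma}\right).
\]
With $\tau=\frac16-\frac\sigma{24}$, write $k_1^{-2}\left(F_4(J)-F_2(u_{2\ell})\right)+\tau(R_1+2R_2)=\sum\gamma_{ij}n_{ij}$. Then $\gamma_{00}=0$ and, using $p\leq q\leq1$,
\begin{align*}
\gamma_{10}&=-\tfrac38+\tfrac p2-\tfrac38p^2-\tfrac q{4p}+3\tau(1-p)\leq-\tfrac18\,,\\
\gamma_{01}&=-\tfrac18-\tfrac{q-p}4+\tfrac{q(2p-q)}8\leq0\,,\\
\gamma_{11}&=\tfrac p4-\tfrac q2+\tfrac{\sigma(1+q)}8-\tfrac{p(1+p)^2+q^3}{4(1+\sigma)}\leq\tfrac{pq^2-q-p^2-p^3}{4(1+\sigma)}<0\,.
\end{align*}
Since $n_{00}>0$ and $R_1=0$, we have $n_{10}+n_{11}>0$. Therefore $F_4(J)-F_2(u_{2\ell})<0$, contradicting \eqref{e:two}.
\end{proof}

\section{A gradient inequality for entire graphs}\label{s:graphs}

The main result of this section is the following proposition. Its first part holds on every cylinder. The $C^2$ norms are unweighted and taken over all of $\cC$.

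\begin{Pro}\label{p:graphs}
Given an integer $M\geq2$, there exist $\epsilon_0,\beta\in(0,1)$ and $C$ so that if $\|u\|_{C^2}\leq\epsilon_0$, then
\begin{align}\label{e:graph1}
|F(u)-F(0)|\leq C\left(\|\cM(u)\|+\|\nabla_yu\|^M\right)^{1+\beta}\,.
\end{align}
If $\cC$ is formally split, then there exist $\nu\geq2$, $\epsilon_0>0$ and $C$ so that if $\|u\|_{C^2}\leq\epsilon_0$, then
\begin{align}\label{e:graph2}
\|\nabla_yu\|^\nu\leq C\left(\|\cM(u)\|+|B(u)|\right)\,.
\end{align}
\end{Pro}

We will compare $u$ with an approximate solution that has the same projection to the kernel. Let $\pi$ be the orthogonal projection to $K$ and $\pi^\perp=1-\pi$.

\begin{Lem}\label{l:lip}
If $\|u\|_{C^2}$ and $\|v\|_{C^2}$ are sufficiently small and $w=u-v$, then
\begin{align}
\|\cM(u)-\cM(v)\|+|B(u)-B(v)|&\leq C\|w\|_{W^{2,2}}\,,\\
\|w\|_{W^{2,2}}&\leq C\|\pi^\perp(\cM(u)-\cM(v))\|+C\|\pi w\|\,.
\end{align}
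\end{Lem}

\begin{proof}
If both $C^2$ norms are at most $\epsilon$, then \eqref{e:M} gives
\[
|\cM(u)-\cM(v)-Lw|\leq C\epsilon\left(|\nabla^2w|+(1+|y|)(|w|+|\nabla w|)\right).
\]
Gaussian integration by parts gives $\||y|\,V\|\leq C\|V\|_{W^{1,2}}$ for any tensor $V$; cf. lemma 3.4 in \cite{CM2}. So the right side has norm at most $C\epsilon\|w\|_{W^{2,2}}$, and $\|Lw\|\leq C\|w\|_{W^{2,2}}$. Separation of variables and the drift Bochner formula give $\|w\|_{W^{2,2}}\leq C(\|Lw\|+\|\pi w\|)$. Both claims about $\cM$ follow for small $\epsilon$. The bound for $B$ holds since its integrand is a smooth function of $(\xi,u,\nabla u)$.
\end{proof}

\subsection{Reduction to the kernel}

Let $a\in K_0$ and $b\in K_+$, with orthonormal coordinates on each. Let $\cP^j_D$ be the Banach space of normal fields that are polynomials in $y$ of degree at most $D$, with coefficients in $C^{j,1/2}(\Gamma)$.

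\begin{Lem}\label{l:reduce}
There is a formal series $U=\sum_\alpha U_\alpha(a)\,b^\alpha$ with $U_0(0)=0$ and
\begin{align}\label{e:LS}
\pi^\perp\cM(U)=0\,,\qquad\pi U=a+b\,.
\end{align}
Each $U_\alpha$ is an analytic germ at $a=0$ with values in some $\cP^2_D$, and $U_0$ is independent of $y$. The series $f=F(U)$ and $g=B(U)$ in $b$ have coefficients that are analytic in $a$, and $\nabla f=-\cM(U)$.
\end{Lem}

\begin{proof}
We solve $\pi^\perp\cM(U)+\pi U=a+b$. The operator $L+\pi$ preserves each Hermite component, so it is an isomorphism $\cP^2_D\to\cP^0_D$ by Schauder theory on $\Gamma$. By \eqref{e:M}, $\cM$ preserves independence of $y$. The analytic implicit function theorem with $D=0$ gives $U_0(a)$.

Let $L_a$ be the linearization of $\cM$ at $U_0(a)$. Since $\cM_i$ is odd in $\nabla_yu$, the variable $y$ enters $L_a$ only through terms $y_i\partial_{y_j}$. Hence $L_a$ maps $\cP^2_D$ to $\cP^0_D$. For each $D$, the operator $\pi^\perp L_a+\pi$ is invertible for small $a$, with inverse analytic in $a$. The coefficient of $b^\alpha$ in the equation expresses $(\pi^\perp L_a+\pi)U_\alpha$ in terms of lower coefficients, as an analytic germ with values in some $\cP^0_D$. This gives $U$ by induction.

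Finally, for $\zeta\in K$ we have $\pi\,\partial_\zeta U=\zeta$ and $\cM(U)\in K$. Thus $\partial_\zeta f=-\int\langle\cM(U),\zeta\rangle\rho$.
\end{proof}

Let $U^M$, $f_M$ and $g_M$ be the truncations at degree $M$ in $b$. These are analytic near the origin, $f_M(0)=F(0)$ and $\nabla f_M(0)=0$.

\begin{Lem}\label{l:compare}
Given $M\geq2$, let $\|u\|_{C^2}$ be sufficiently small. Write $\pi u=a+b$ and $\Lambda=\|\cM(u)\|+|b|^M$. Then, at $(a,b)$,
\begin{align}
|\nabla f_M|+|B(u)-g_M|&\leq C\Lambda\,,\label{e:c1}\\
|F(u)-f_M|&\leq C\Lambda^{1+\frac1M}\,,\label{e:c2}\\
\|\nabla_yu\|&\leq C(|b|+\Lambda)\,.\label{e:c3}
\end{align}
\end{Lem}

\begin{proof}
Let $D\geq1$ bound the degree of $U^M$ in $y$. Fix a cutoff $\chi$ that is one on $B_1$ and zero outside $B_2$, and set
\[
v=U_0(a)+\chi\big(|b|^{\frac1{2D}}y\big)\left(U^M(a,b)-U_0(a)\right).
\]
Then $\|v\|_{C^2}\leq C(|a|+|b|^{1/2})$ is small and $\|\nabla_yv\|\leq C|b|$.

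Where $|y|\leq|b|^{-1/(2D)}$, Taylor's theorem applies to $\cM(v)$ and to the integrands of $F(v)$ and $B(v)$. Each agrees with the degree $M$ truncation of its formal series, up to $|b|^{M+1}$ times a fixed polynomial in $|y|$. On the complement, all terms grow at most polynomially, and their Gaussian integrals vanish to infinite order in $|b|$. Since $\nabla f_M$ and $\nabla f$ agree through degree $M-1$, we get
\begin{align*}
|F(v)-f_M|&\leq C|b|^{M+1}\,,\\
\|\cM(v)+\nabla f_M\|+|B(v)-g_M|+\|\pi v-a-b\|&\leq C|b|^M\,.
\end{align*}
As $\nabla f_M\in K$, Lemma \ref{l:lip} gives $\|u-v\|_{W^{2,2}}\leq C\Lambda$, and then \eqref{e:c1} and \eqref{e:c3}. It also gives $\|\cM\|\leq C\Lambda$ along the segment from $v$ to $u$. Hence $|F(u)-F(v)|\leq C\Lambda^2$, which gives \eqref{e:c2}.
\end{proof}

\subsection{From formal arcs to an inequality}

We use three classical theorems.
\begin{itemize}
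\item \emph{\L ojasiewicz}, \cite{Lo}: If $h$ is analytic and $\nabla h(0)=0$, then $|h-h(0)|\leq C|\nabla h|^{1+\beta}$ near $0$ for some $\beta>0$.
\item \emph{Real Nullstellensatz for formal series}, \cite{R}, \cite[Corollary 4.8]{AS}: Let $\mathcal I\subset\RR[[X_1,\dots,X_r]]$ be an ideal. If $h$ vanishes on every arc $X(s)\in(s\RR[[s]])^r$ on which $\mathcal I$ vanishes, then $h^{2j}$ plus a sum of squares lies in $\mathcal I$ for some $j\geq1$.
\item \emph{Artin approximation}, \cite{Ar}: A finite system of real analytic equations $G(X,Y(X))=0$ with a formal power series solution has a convergent solution.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{p:graphs}]
The Gaussian Poincar\'e inequality gives $|b|\leq\sqrt2\,\|\nabla_yu\|$. Thus \eqref{e:graph1} follows from \eqref{e:c1}, \eqref{e:c2} and the \L ojasiewicz inequality for $f_M$, taking $\beta\leq1/M$.

Suppose that $\cC$ is formally split. Let $\mathcal I\subset\RR[[a,b]]$ be generated by the components $H_i$ of $\nabla f$ and $g$. If $\mathcal I$ vanishes on an arc $(a(s),b(s))$, then $U(a(s),b(s))$ is a balanced formal deformation; its coefficients are smooth by elliptic regularity. It is therefore independent of $y$, and $b(s)=0$ by \eqref{e:LS}. The Nullstellensatz with $h=|b|^2$ gives $\nu=4j$ and formal series $P_i$, $V_i$ with
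\[
|b|^\nu+\sum P_i^2=\sum V_iH_i\,.
\]

Fix $M>\nu$ and equate the coefficients of $b^\alpha$ for $|\alpha|<M$. This is a finite system for the corresponding coefficients of the $P_i$ and $V_i$, which are formal series in $a$. The system is polynomial in these unknowns and analytic in $a$. By Artin's theorem it has a convergent solution. Evaluating at small real $(a,b)$ and dropping the squares gives
\[
|b|^\nu\leq C\left(|\nabla f_M|+|g_M|+|b|^M\right).
\]
By \eqref{e:c1}, the right side is at most $C(\|\cM(u)\|+|B(u)|+|b|^M)$. Since $M>\nu$, we can absorb the last term. Combining this with \eqref{e:c3} gives \eqref{e:graph2}.
\end{proof}

\section{Uniqueness of tangent flows}

Given $S\geq3$ and $\epsilon>0$, we will consider the following situation:
\begin{enumerate}
\item[($\star$)] $\Sigma_t$, $t\in[0,S]$, is a rescaled MCF with $\dist(\Sigma_0,\cC)\leq\epsilon$ and
\[
\delta:=\left(F(\Sigma_0)-F(\Sigma_S)\right)^{\frac12}\leq\epsilon\,.
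\]
The time $t_*\in[S-2,S-1]$ has $\|\phi(t_*)\|\leq\delta$, and $\omega=\omega(\Sigma_{t_*})$.
\end{enumerate}
Such a time $t_*$ always exists by Lemma \ref{l:move}. For fixed $S$, that lemma and \eqref{e:TI} also show that
\begin{align}\label{e:small}
\sup_t\dist(\Sigma_t,\cC)\to0\,,\quad T(\Sigma_{t_*})\to T(\cC)\,,\quad\omega\to0\qquad\text{as }\epsilon\to0\,.
\end{align}

Uniqueness will come from the next inequality, which is the precise form of \eqref{e:rough}.

\begin{Thm}\label{t:discrete}
Given any cylinder $\cC$ and an integer $M\geq2$, there exist $S$, $C$ and $\epsilon,\beta\in(0,1)$ so that ($\star$) implies
\begin{align}\label{e:d1}
|F(\Sigma_{t_*})-F(\cC)|\leq C\left(\delta+\omega^M\right)^{1+\beta}\,.
\end{align}
If $\cC$ is formally split and $M\geq\nu$, where $\nu$ is from Proposition \ref{p:graphs}, then also
\begin{align}\label{e:d2}
\omega^M\leq C\,\delta\,.
\end{align}
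\end{Thm}

To prove it, we replace $\Sigma_{t_*}$ by an entire graph. The following theorem does this; its proof is in the last subsection.

\begin{Thm}\label{t:graph}
Given $M\geq2$ and $\epsilon_0>0$, there exist $S$, $\epsilon$ and $C$ so that the following holds whenever ($\star$) does and $\delta+\omega<\eta\leq\delta+\omega+\epsilon$. After a rotation, $\RR^m$ is spanned by eigenvectors for the $m$ smallest eigenvalues of $T(\Sigma_{t_*})$, and there is a normal field $u$ on $\cC$ with $\|u\|_{C^2}\leq\epsilon_0$ and
\begin{align}\label{e:g}
\|\cM(u)\|^2+|F(\Sigma_{t_*})-F(u)|+|T(\Sigma_{t_*})-T(u)|\leq C\left(\delta+\eta^M\right)^2\,.
\end{align}
\end{Thm}

\begin{proof}[Proof of Theorem \ref{t:discrete} assuming Theorem \ref{t:graph}]
Choose $\epsilon_0$ so that Proposition \ref{p:graphs} applies with $2M$ in place of $M$. By \eqref{e:eperp}, $\|\nabla_yu\|^2$ is comparable to $\Tr_{\RR^m}T(u)$. So \eqref{e:g} gives $\|\nabla_yu\|^2\leq C\eta$. Then \eqref{e:graph1} and \eqref{e:g} give
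\[
|F(\Sigma_{t_*})-F(\cC)|\leq C\left(\delta+\eta^M\right)^{1+\beta}\,.
\]
Letting $\eta$ decrease to $\delta+\omega$ gives \eqref{e:d1}.

The off-diagonal block of $T(\Sigma_{t_*})$ vanishes, so $|B(u)|\leq C(\delta+\eta^M)^2$. If $\cC$ is formally split, then \eqref{e:graph2} gives
\[
\omega\leq C\|\nabla_yu\|^2+C\left(\delta+\eta^M\right)^2\leq C\left(\delta+\eta^M\right)^{\frac2\nu}\,.
\]
Hence $\omega^{\nu/2}\leq C(\delta+\omega^M)$. Since $M>\nu/2$ and $\omega$ is small, the last term can be absorbed. This gives \eqref{e:d2}.
\end{proof}

\subsection{Proof of uniqueness}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:nogaps}]
Put the point at the origin in space-time and let $\Sigma_t$ be the rescaled flow. Then $F(\Sigma_t)$ decreases to $F(\cC)=\Theta(0,0)$, and $\Sigma_t\to\cC$ along some sequence of times tending to infinity. Fix $S$, $\epsilon$ and $\beta$ from Theorem \ref{t:discrete}, with $M=\nu$ for Theorem \ref{t:main} and $M=2$ for Theorem \ref{t:nogaps}. Let $\bar t$ be a large time in the sequence, and set
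\[
E_j=F(\Sigma_{\bar t+jS})-F(\cC)\,,\qquad\delta_j^2=E_j-E_{j+1}\,.
\]
We claim that, with $C$ independent of $\bar t$ and $j$,
\begin{align}\label{e:loj}
E_j\leq C\,\delta_j^{1+\beta}\qquad\text{whenever }\dist(\Sigma_{\bar t+jS},\cC)\leq\epsilon\,.
\end{align}
Let $t_*$ be as in ($\star$) for the $j$-th interval, and set $E=F(\Sigma_{t_*})-F(\cC)$. Since $E_j\leq E+\delta_j^2$, it suffices to bound $E$. If $\cC$ is formally split, then \eqref{e:d1} and \eqref{e:d2} do this.

Suppose instead that there are no gaps, and take the points $(x_i,t_i)$ for $r=\frac12\e^{-t_*/2}$. Set $z_i=\e^{t_*/2}x_i$ and $a_i=\e^{t_*}t_i$. Huisken's monotonicity formula, \cite{H}, centered at $(x_i,t_i)$ gives
\[
F_{z_i,1+a_i}(\Sigma_{t_*})\geq\Theta(x_i,t_i)\geq F(\Sigma_{t_*})-E\,.
\]
We have $|z_i|\leq\frac12$, $|a_i|\leq\frac14$ and $|z_1\wedge\dots\wedge z_m|\geq2^{-m}\kappa$. Lemma \ref{l:center} therefore gives $\omega^2\leq C(E+\delta_j)$. By \eqref{e:d1}, $E\leq C(\delta_j+E)^{1+\beta}$. As $E$ is small, this implies $E\leq C\delta_j^{1+\beta}$, proving \eqref{e:loj}.

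Set $\theta=\frac\beta{1+\beta}$. If \eqref{e:loj} applies and $E_j>0$, then concavity gives
\[
E_j^\theta-E_{j+1}^\theta\geq\theta\,E_j^{-\frac1{1+\beta}}\,\delta_j^2\geq C^{-1}\delta_j\,.
\]
The resulting bound on $\delta_j$ is trivial when $E_j=0$. By Lemma \ref{l:move}, the flow thus moves at most $CE_0^\theta$ in the metric $\dist$ for as long as \eqref{e:loj} applies. For $\bar t$ large, both this and $\dist(\Sigma_{\bar t},\cC)$ are below $\epsilon/2$. By induction, \eqref{e:loj} applies for all $j$, and $\sum\delta_j<\infty$. Hence $\Sigma_t$ converges, and the limit must be $\cC$. The convergence is smooth on compact sets by (F2).

Finally, \eqref{e:loj} gives $E_j-E_{j+1}\geq C^{-1}E_j^{2/(1+\beta)}$, so $E_j\leq Cj^{-(1+\beta)/(1-\beta)}$. Summing the $\delta_i$ for $i\geq j$ gives
\begin{align}\label{e:rate}
\dist(\Sigma_t,\cC)\leq C\,t^{-\frac\beta{1-\beta}}
\end{align}
for large $t$, with $C$ depending on the flow.
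\end{proof}

\begin{proof}[Proof of Corollary \ref{c:apps}]
A shrinker is a static rescaled flow, so $\delta=0$. Theorem \ref{t:discrete} then gives $\omega=0$ and $F=F(\cC)$, which is (1).

For (2), apply \eqref{e:graph1} to fields independent of $y$. It shows that $F$ is locally constant on the space of closed embedded shrinkers with the $C^2$ topology. This space is second countable, so $\Theta$ takes countably many values on $\mathcal B$. Fix one value, and let $Z$ be the set of points of $\mathcal B$ with this value that lie on the given submanifold. Almost every point of $Z$ has density one for the outer measure $\mathcal H^m$ restricted to $Z$, and there are no gaps at such a point. Theorem \ref{t:nogaps} shows that $Z$ has no such points, so $\mathcal H^m(Z)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:graph}}

Fix $S$ with $\e^{S-2}\geq40M$, and fix $r_0$ with $r_0^2\geq4n+4$ and $\Gamma\subset B_{r_0-1}$. The kernel of $T(\cC)$ is $\RR^m$. So, by \eqref{e:small}, the required rotation can be chosen to tend to the identity as $\epsilon\to0$. In particular, \eqref{e:small} still holds after rotating, and $\eta\to0$ as $\epsilon\to0$. Lemma \ref{l:move} gives
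\begin{align}\label{e:avg}
\int_0^1\Tr_{\RR^m}T(\Sigma_t)\,dt\leq\omega+C\delta\leq C\eta\,.
\end{align}
Define $R$ and $\bar R$ by $\e^{-4R^2}=\eta$ and $\bar R=\e^{(S-2)/2}R$. Then $\e^{-\bar R^2/5}\leq\eta^{2M}$.

\vskip1mm
\noindent\emph{Step 1: The flow is a graph along the axis.} Given $\epsilon_1>0$, we claim that for $\epsilon$ small the part of $\Sigma_{t_*}$ in
\[
\Omega=\{|\xi|\leq r_0+1\,,\ |y|\leq\bar R\}
\]
is a multiplicity one graph over $\Gamma\times B_{\bar R}$ with $C^2$ norm at most $\epsilon_1$.

Suppose not. Then there are flows $\Sigma^i_t$ with $\epsilon_i\to0$, and points $\bar y_i$ with $|\bar y_i|\leq\bar R_i$, so that this fails over the unit ball about $\bar y_i$. Set $y_i=\e^{-t^i_*/2}\bar y_i$, so that $|y_i|\leq R_i$. The translates $\tilde\Sigma^i_t=\Sigma^i_t-\e^{t/2}y_i$ are again rescaled MCFs with the same entropy bound.

Fix $\psi\in C_c^\infty(B_r)$ and drop the index $i$. For a unit vector $v\in\RR^m$ and any translate $\hat\psi$ of $\psi$, the first variation formula for the field $\hat\psi\,v$ gives
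\[
\int_{\Sigma_t}\partial_v\hat\psi=\int_{\Sigma_t}\left(\langle\nabla\hat\psi,v^\perp\rangle+\hat\psi\,\langle\bH,v^\perp\rangle\right).
\]
For $t\in[0,1]$, integrate this along the segment from $0$ to $\e^{t/2}y$, which has direction $v$ and length at most $2R$. All the supports lie in $B_{2R+r}$, and $\|\bH\|\leq\|\phi\|+C$. By Cauchy--Schwarz and \eqref{e:avg},
\[
\int_0^1\left|\int_{\tilde\Sigma_t}\psi-\int_{\Sigma_t}\psi\right|dt\leq C_\psi\,R\,\e^{\frac{(2R+r)^2}4}\,\eta^{\frac12}=C_\psi\,R\,\e^{-R^2+Rr+\frac{r^2}4}\,.
\]
This tends to zero along the sequence.

By (F1), a subsequence of $\tilde\Sigma^i_t$ converges to a rescaled MCF. By the last estimate and \eqref{e:small}, the limit is $\cC$ for almost every $t\in(0,1)$. Using \eqref{e:brakke} on either side of a given time, it is $\cC$ for every $t\in(0,1)$. By (F3), it is $\cC$ for every $t\in(0,S)$. By (F2), the convergence is then smooth on compact sets, uniformly for $t\in[S-2,S-1]$. Since $\tilde\Sigma^i_{t^i_*}=\Sigma^i_{t^i_*}-\bar y_i$, this contradicts the choice of $\bar y_i$.

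\vskip1mm
\noindent\emph{Step 2: There is little area elsewhere.} By the entropy bound, the part of $\Sigma_{t_*}$ with $|y|\geq\bar R-1$ has Gaussian area at most $C\e^{-\bar R^2/5}\leq C\eta^{2M}$.

To handle the part far from the axis, let $\zeta(|\xi|)\in[0,1]$ vanish for $|\xi|\leq r_0$ and equal one for $|\xi|\geq r_0+1$. Use \eqref{e:fv} with $Y=\zeta\,\xi$, together with $\langle\phi,\xi\rangle\leq|\phi|^2+\frac14|\xi|^2$, to get
\[
\int_{\Sigma_{t_*}}\zeta\left(\tfrac14|\xi|^2-n\right)\rho\leq\|\phi\|^2+C\int_{\Sigma_{t_*}\cap\{r_0\leq|\xi|\leq r_0+1\}}\rho\,.
\]
By Step 1, the last region contains no points with $|y|\leq\bar R$. Since $\frac14r_0^2-n\geq1$, the part with $|\xi|\geq r_0+1$ has Gaussian area at most $\delta^2+C\eta^{2M}$.

\vskip1mm
\noindent\emph{Step 3: Cutting off.} Let $u$ be the graph from Step 1, multiplied by a cutoff in $y$ that is one on $B_{\bar R-1}$ and zero outside $B_{\bar R}$. For $\epsilon_1$ small, $\|u\|_{C^2}\leq\epsilon_0$. The graph of $u$ and $\Sigma_{t_*}$ agree in $\Omega\cap\{|y|\leq\bar R-1\}$. Outside this set, each has Gaussian area at most $C(\delta^2+\eta^{2M})$. This bounds the differences of $F$ and of $T$ in \eqref{e:g}.

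Finally, $|\cM(u)|\leq C|\phi|$ where $|y|\leq\bar R-1$, and the Gaussian measures on $\cC$ and on the graph are comparable. Elsewhere, $|\cM(u)|\leq C(1+|y|)$. Therefore $\|\cM(u)\|^2\leq C\delta^2+C\e^{-\bar R^2/5}$, which completes the proof. \qed

\end{document}
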